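\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\numberwithin{equation}{section}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat}
\title{The buckling pressure and the energy barrier\\ of thin closed shells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine, within three dimensional nonlinear elasticity, the external pressure at which a closed shell with thickness of order $h$ buckles. For every smooth mid-surface and thickness profile it equals $(\lambda_*+o(1))h^2$, with an explicit $\lambda_*$ that is positive exactly when the Gaussian curvature is positive. This proves Zoelly's formula for the sphere and the local buckling formula for convex shells, and shows that the uniform sphere is the strongest shell. We also prove that below this pressure the unbuckled state is protected by an energy barrier of order $h^4$. For a sphere loaded to the fraction $1-\eps$ of its buckling pressure, with $\eps$ small, the barrier is of order $\eps^2h^4$, whereas along axisymmetric paths it is of order $\eps^{3/2}h^4$. Hence near the buckling pressure the single dimple, which is commonly used to compute the barrier, overestimates it by an unbounded factor. The proofs rest on the idea behind the Korn interpolation inequality.
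\end{abstract}

\section{Introduction}

Let $S\subset\R^3$ be a connected closed embedded $C^\infty$ surface with outward unit normal $n$, let $g\colon S\to(0,\infty)$ be smooth, and let $h>0$ be small. We consider the elastic shell
\begin{equation}\label{1.1}
\Omega=\{x+hg(x)s\,n(x)\ :\ x\in S,\ |s|<1/2\}
\end{equation}
loaded by a hydrostatic pressure $p$ on its outer face. Two questions about it are classical: at which pressure does it buckle, and how much energy is needed to make it buckle at a lower pressure?

For the unit sphere with $g=1$, shell theory answers the first question by Zoelly's formula of 1915 \cite{Zo},
\begin{equation}\label{1.2}
p_c=\frac{2Yh^2}{\sqrt{3(1-\nu^2)}},
\end{equation}
where $Y$ is Young's modulus and $\nu$ is Poisson's ratio. See \cite{Fu} for a formal asymptotic analysis of the sphere in finite elasticity. For other convex shells a formula is obtained by freezing the coefficients in the shallow shell equations, a method that goes back to Rabotnov, see \cite{TS}. A rigorous three dimensional theory of buckling was initiated by Grabovsky and Truskinovsky \cite{GT}. It has produced the buckling load of the axially compressed circular cylinder \cite{GH} and its scaling for other convex cylinders \cite{HR}. In these cases the unbuckled state is a homogeneous deformation. For elliptic shells the scaling of the Korn constant is known \cite{Ha1,Yao}, but the application to buckling in \cite{Ha4} assumes that a suitable unbuckled branch exists. The recent $\Gamma$-limits in \cite{GR} concern a pressure that acts equally on both faces. As far as we know, the buckling pressure of a general convex shell has not been derived from nonlinear elasticity.

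The second question originates in the work of von K\'arm\'an and Tsien \cite{KT} on the collapse of spheres well below (\ref{1.2}). Hor\'ak, Lord and Peletier \cite{HLP} studied it as a mountain pass problem in a shallow shell model of the cylinder. For the sphere, the barrier is commonly computed as the energy of an unstable axisymmetric dimple. This was done numerically by Hutchinson and Thompson \cite{HT}, and Baumgarten and Kierfeld \cite{BK} found by formal expansions that this energy vanishes like $(1-p/p_c)^{3/2}$. Such computations leave open whether a cheaper path to buckling exists.

We answer both questions. In particular we show that a cheaper path does exist, and that the true exponent is $2$. Two known estimates lie behind the analysis. The first is the rigidity estimate of Friesecke, James and M\"uller \cite{FJM}: \textit{if $D\subset\R^3$ is a bounded Lipschitz domain and $y\in H^1(D,\R^3)$, then for some $R\in SO(3)$,}
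\begin{equation}\label{1.3}
\|\nabla y-R\|_{L^2(D)}\le C\|\dist(\nabla y,SO(3))\|_{L^2(D)},
\end{equation}
\textit{where $C$ is invariant under dilations and uniform over uniformly bi-Lipschitz images of $D$.} The second is Harutyunyan's Korn interpolation inequality \cite{Ha2}, which has a nonlinear counterpart \cite{Ha3}: \textit{in a thin domain around a surface with local principal coordinates, every $u\in H^1$ satisfies, in $L^2$ norms,}
\begin{equation}\label{1.4}
\|\nabla u\|^2\le C\left(\frac{\|u\cdot n\|\,\|\sym\nabla u\|}{h}+\|u\|^2+\|\sym\nabla u\|^2\right).
\end{equation}
The idea of \cite{Ha2} is that local estimates at the scale $h$ bound second derivatives by the strain divided by $h$, so that after interpolation only the field $u$ itself remains to be estimated. In Lemma~\ref{lem:5.1} we use this to control the square of the rotation, and hence the geometric nonlinearity, up to the energy $h^4$ of the barrier. The exact constant is then found by testing the strain with an explicit stress. The exponents $2$ and $3/2$ come from a second interpolation, Lemma~\ref{lem:4.2}, in which the second derivatives are replaced by the Helmholtz operator that annihilates the buckling modes.

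\section{Notation}

We identify $\Omega$ with $S\times(-1/2,1/2)$ through (\ref{1.1}) and set
$$\bar f=\int_{-1/2}^{1/2}f\,ds,\qquad \av f=\frac1h\int_\Omega f=\iint f\,g\,(1+O(h))\,ds\,dA,\qquad \|f\|_q=\av{|f|^q}^{1/q}.$$
For functions on a surface, $\|\cdot\|_q$ is the usual norm. We write $\|\cdot\|=\|\cdot\|_2$, and $O_2(r)$ denotes a field with $L^2$ norm at most $Cr$. Unless stated otherwise, the constants $c,C,h_0>0$ depend only on $S$, $g$ and the material, and $h<h_0$.

Let $P=I-n\otimes n$, let $\nabla_S$ be the componentwise surface gradient at fixed $s$, let $b=\nabla_Sn$, and let $K$ be the Gaussian curvature. We call $S$ an \emph{ovaloid} if $b$ is positive definite on every tangent plane. For fields on $\Omega$,
\begin{equation}\label{2.1}
\nabla_Su=\nabla u\,(P+hgs\,b+hs\,n\otimes\nabla g),\qquad \partial_su=hg\,\nabla u\,n.
\end{equation}
On scalars and tangent fields on $S$, $\nabla$ is the covariant derivative. If $v=U+wn$ with $U$ tangent, then
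\begin{equation}\label{2.2}
\nabla_Sv=\nabla U+wb+n\otimes(\nabla w-bU),\qquad \gamma(v):=\sym(P\nabla_Sv)=\sym\nabla U+wb.
\end{equation}
The cofactor of a tangential tensor $B$ is $\wh B=(\tr B)P-B^T$. For tangent fields $X,X'$ and a fixed smooth function $a$, integration by parts gives
\begin{equation}\label{2.3}
\Big|\int_Sa\,\wh{\nabla X}:\nabla X'\Big|\le C\|X\|\,\|X'\|_{H^1},
\end{equation}
because the second derivatives of $X'$ cancel up to a curvature term.

The energy density $W\colon\R^{3\times3}\to[0,\infty]$ is Borel, frame indifferent and smooth near $SO(3)$, with $W(I)=0$ and
\begin{equation}\label{2.4}
W(F)\ge c\big(\dist^2(F,SO(3))+\dist^3(F,SO(3))\big).
\end{equation}
The tensor $\LL=D^2W(I)$ is isotropic with constants $Y,\nu$. Put $k=(12(1-\nu^2))^{-1/2}$, $Q(G)=\LL G:G$, and $Q^*(T)=\LL^{-1}T:T$ for symmetric $T$. For symmetric tangential $E$ and $T$ we have
\begin{equation}\label{2.5}
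\begin{aligned}
\LL_2E&:=\LL\Big(E-\frac{\nu\tr E}{1-\nu}\,n\otimes n\Big)=12k^2Y\big((\tr E)P-(1-\nu)\wh E\big),\\
Q^*(T)&=Y^{-1}\big((\tr T)^2-(1+\nu)\wh T:T\big),\qquad Q_2(E):=\LL_2E:E=Q^*(\LL_2E).
\end{aligned}
\end{equation}
Write $p=\lambda h^2$. The total energy of $y\in W^{1,3}(\Omega,\R^3)$ is
$$\E(y)=\int_\Omega W(\nabla y)+\lambda h^2\mathcal V(y),\qquad \mathcal V(y)=\frac13\int_\Omega\cof\nabla y:\nabla(\chi y),\qquad \chi=s+\frac12.$$
By the Piola identity, $\mathcal V(y)$ is the volume enclosed by the deformed outer face, so $\E$ is invariant under rigid motions. The first variation divided by $h$ is
\begin{equation}\label{2.6}
\mathcal R(y)[\phi]=\av{DW(\nabla y):\nabla\phi+\lambda h^2\cof\nabla y:\nabla(\chi\phi)}.
\end{equation}
An \emph{equilibrium} is a map $y_0\in C^1(\bar\Omega,\R^3)$ with gradient near $SO(3)$ and $\mathcal R(y_0)=0$. It is \emph{stable} if the second variation is nonnegative. We write $F_0=\nabla y_0$ and denote by $\sigma=DW(F_0)F_0^T$ its symmetric stress. Since $|\nabla\chi|\le C/h$, the remainder $\mathcal P(u)=\mathcal V(y_0+u)-\mathcal V(y_0)-D\mathcal V(y_0)[u]$ obeys
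\begin{equation}\label{2.7}
|\mathcal P(u)|\le C\av{(|\nabla u|+|\nabla u|^2)(|u|+h|\nabla u|)}.
\end{equation}
We measure the distance of $y$ from $y_0$ by
$$d(y)=\|\dist(\nabla y\,F_0^{-1},SO(3))\|.$$

Finally, let $\mathcal V_0$ be the volume enclosed by $S$ and put $\mathcal M(u)=\mathcal V_0^{-1}\int_S\bar u\otimes n$, which equals $\nabla u$ for affine $u$. Let $\HH$ be the space of $u\in H^1(\Omega,\R^3)$ such that $\int_S\bar u=0$ and $\mathcal M(u)$ is symmetric. By (\ref{2.1}), Poincar\'e's inequality holds on $\HH$ in every $L^q$, uniformly in $h$.

\section{Main results}

On an ovaloid there is a unique symmetric tangential tensor $N$ with
\begin{equation}\label{3.1}
\dv N=0,\quad N:b=1,\qquad\text{that is,}\qquad \int_SN:\nabla_S\phi=\int_Sn\cdot\phi\quad\text{for all }\phi,
\end{equation}
see Lemma~\ref{lem:4.1}. It is the compressive membrane force due to a unit pressure. Define
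\begin{equation}\label{3.2}
\lambda_*=\max\{\lambda\ :\ \lambda N\le2kYg^2\,\wh b\ \text{ everywhere on }S\},\qquad \eps=1-\lambda/\lambda_*,
\end{equation}
where the inequality is between quadratic forms. If $S$ is not an ovaloid, set $\lambda_*=0$.

\begin{theorem}[The buckling pressure]\label{th:3.1}
(i) Let $S$ be an ovaloid. There is $C_0>0$ such that for $C_0h^{1/4}\le\eps\le1$ there exists an equilibrium $y_0$, unique up to rigid motions, with
\begin{equation}\label{3.3}
|\nabla y_0-I|\le Ch,\qquad |\sigma+\lambda hN/g|\le Ch^2\qquad\text{in }\Omega.
\end{equation}
It is stable, and moreover
\begin{equation}\label{3.4}
\E(y)-\E(y_0)\ge c\eps h\,d(y)^2\qquad\text{whenever }d(y)\le c\eps h^{3/2}.
\end{equation}
(ii) Let $S$ be arbitrary, $\lambda>\lambda_*$ and $M>0$. For all sufficiently small $h$, no stable equilibrium satisfies $\|\nabla y_0-I\|_\infty\le Mh$.
\end{theorem}

The \emph{energy barrier} of the state $y_0$ in (i) is
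$$\mathcal B=\inf\ \sup_{0\le\alpha\le1}\big(\E(y^\alpha)-\E(y_0)\big),$$
where the infimum is over all continuous paths in $W^{1,3}$ with $y^0=y_0$ and $\E(y^1)<\E(y_0)$. For the sphere, $\mathcal B_{\rm ax}$ is the same infimum over paths of axisymmetric maps, that is, maps commuting with the rotations about a fixed axis.

\begin{theorem}[The energy barrier]\label{th:3.2}
(i) Let $S$ be an ovaloid and $0<\eps<1$. Then $c\eps^3h^4\le\mathcal B\le C(\eps)h^4$ for $h<h_0(\eps)$.

(ii) Let $S$ be the unit sphere and $g=1$. There is $\eps_0>0$ such that for $0<\eps<\eps_0$ and $h<h_0(\eps)$,
\begin{equation}\label{3.5}
c\eps^2h^4\le\mathcal B\le C\eps^2h^4,\qquad c\eps^{3/2}h^4\le\mathcal B_{\rm ax}\le C\eps^{3/2}h^4.
\end{equation}
All the lower bounds hold in the whole range $C_0h^{1/4}\le\eps\le1$.
\end{theorem}

Formula (\ref{3.2}) also solves the analogue for shells of the problem of the strongest column \cite{Ke}. The amount of material is $h\int_Sg$ to leading order.

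\begin{theorem}[The strongest shell]\label{th:3.3}
For all $S$ and $g$,
$$\lambda_*\le\frac{2Y}{\sqrt{3(1-\nu^2)}}\left(\frac{1}{3\mathcal V_0}\int_Sg\right)^2,$$
with equality if and only if $S$ is a sphere and $g$ is constant.
\end{theorem}

Three geometric situations are covered by Theorem~\ref{th:3.1}.
\begin{itemize}
\item[1.] The unit sphere with $g=1$. Here $N=P/2$ and $\lambda_*=4kY$, which is (\ref{1.2}).
\item[2.] General ovaloids. Contracting (\ref{3.2}) with $b$ gives
\begin{equation}\label{3.6}
\lambda_*\le4kY\min_S\,g^2K.
\end{equation}
The right hand side is the value given by Pogorelov's geometric theory \cite{Po}. It can be attained only if $N$ is proportional to $\wh b$ at the minimum points.
\item[3.] All other closed surfaces. They have no stable unbuckled state at pressures of order $h^2$.
\end{itemize}
As in \cite{GT,GH}, buckling means here that the states with displacement gradient of the order of the membrane strain lose stability. We make no claim about states that have already buckled. The number $\eps_0$ is not computed, so (\ref{3.5}) does not conflict with the use of the single dimple at moderate pressures.

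\section{Inequalities in two dimensions}

The first lemma collects classical facts. Part (a) is the Korn-Poincar\'e inequality to which interpolation will reduce the gradient estimates.

\begin{lemma}\label{lem:4.1}
Let $S$ be an ovaloid.

(a) If $v=U+wn$ has mean zero and $\int_Sv\otimes n$ is symmetric, then $\|U\|_{H^1}+\|w\|\le C\|\gamma(v)\|$.

(b) For every smooth $f$ orthogonal to the infinitesimal rigid motions there is a smooth $v$, depending linearly and continuously on $f$, with $\int_Sg\,\LL_2\gamma(v):\nabla_S\phi=\int_Sf\cdot\phi$ for all $\phi$.

(c) Problem (\ref{3.1}) has exactly one solution in $L^2$, and it is smooth.
\end{lemma}

\begin{proof}
Since $\det\sym(U\otimes\xi)\le0<\det b$, the operator $U\mapsto\sym\nabla U$, taken modulo multiples of $b$, is elliptic. Hence $\|U\|_{H^1}+\|w\|\le C(\|\gamma(v)\|+\|U\|)$, and the kernel of $\gamma$ consists of smooth fields. By the infinitesimal rigidity of ovaloids \cite[Chapter 12]{Sp}, smooth solutions of $\gamma(v)=0$ are infinitesimal rigid motions. Compactness now gives (a). Part (b) follows from the Lax-Milgram lemma and, after $w$ is eliminated algebraically, from elliptic regularity.

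Existence in (c) is (b) with $f=n$. The difference $N'$ of two solutions solves the elliptic system $\dv N'=0$, $N':b=0$, so it is smooth. This system says that the vector valued form $N'(n\times dx)$ is closed, hence equal to some $d\omega$. By the symmetry of $N'$ the form $\omega\times dx$ is closed too, hence equal to some $dv$. Then $\gamma(v)=0$, so $\omega$ is constant and $N'=0$.
\end{proof}

The next lemma determines the exponents in (\ref{3.5}). On any surface put
$$\T(v)=\int\wh{\nabla^2v}\,\nabla v\cdot\nabla v.$$

\begin{lemma}\label{lem:4.2}
Let $v$ be a smooth function on a sphere of radius $L\ge2$ with $\|v\|_{H^2}\le\delta$, and put $a=\|\Delta v+v\|$. Then, with an absolute constant $C$,
\begin{equation}\label{4.1}
|\T(v)|\le C\delta^2(a+L^{-1/2}\delta),\qquad\|\nabla v\|_4^4\le C\delta^4.
\end{equation}
If $v$ is axisymmetric and $X=\delta(a+\delta/L)$, then
\begin{equation}\label{4.2}
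|\T(v)|\le CX^{3/2},\qquad\|\nabla v\|_4^4\le C\delta^2X.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1. The plane.} \textit{For real $v\in H^2(\R^2)$ one has $|\T(v)|\le C\delta^2a$.}

We use the Cauchy-Schwarz argument for transversal interactions that is standard for dispersive equations, see \cite{Tao}. The form $\T$ comes from a trilinear form bounded on $H^2$. The part of $v$ with frequencies outside $\mathcal A=\{||\xi|-1|\le1/10\}$ has $H^2$ norm at most $Ca$. We may therefore assume that the modulus $f$ of the Fourier transform of $v$ is supported in $\mathcal A$. Then $|\T(v)|\le C\int_{\mathcal A}f\,(f*f)$.

Let $m(\xi)=r^2+(|\xi|-1)^2$ with $r>0$, and fix $\zeta\in\mathcal A$. On $\mathcal A\cap(\zeta-\mathcal A)$ the map $\xi\mapsto(|\xi|,|\zeta-\xi|)$ is at most two-to-one. Its Jacobian is the sine of an angle of an almost equilateral triangle, so it is bounded below. Thus
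$$(f*f)(\zeta)^2\le(mf^2*mf^2)(\zeta)\int_{\mathcal A\cap(\zeta-\mathcal A)}\frac{d\xi}{m(\xi)m(\zeta-\xi)}\le\frac C{r^2}(mf^2*mf^2)(\zeta).$$
Consequently $|\T(v)|\le C\delta r^{-1}\int mf^2\le C\delta(r\delta^2+a^2/r)$, and we take $r=a/\delta$.

\textbf{Step 2. The sphere.} The embedding $H^1\subset L^4$ is uniform in $L$, which gives the second bound in (\ref{4.1}). Choose cutoffs $\zeta_j\geq0$ with $\sum\zeta_j^3=1$, supported in geodesic discs of radius $L^{1/2}$ with bounded overlap, such that $|\nabla\zeta_j|+|\nabla^2\zeta_j|\le CL^{-1/2}$. In normal coordinates on each disc the metric is Euclidean up to $O(1/L)$ in $C^1$. Regarding $v_j=\zeta_jv$ as functions on $\R^2$, we obtain
$$\Big|\T(v)-\sum\T(v_j)\Big|\le CL^{-1/2}\delta^3,\quad\sum\|v_j\|_{H^2}^2\le C\delta^2,\quad\|\Delta v_j+v_j\|\le C(a+L^{-1/2}\delta).$$
Step 1 now yields (\ref{4.1}).

\textbf{Step 3. Axisymmetric functions.} Let $r$ be the distance from a pole, $\varrho=L\sin(r/L)$, and $f=v''+\varrho'v'/\varrho+v$, so that $\|f\|=a$. Put $H=\varrho(v'^2+v^2)+\varrho'vv'$. Since $\varrho\varrho''-\varrho'^2=-1$,
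$$H'=2\varrho fv'+\varrho'fv-vv'/\varrho.$$
On the interval $\{\varrho\ge1\}$, the function $H$ lies between $\frac12$ and $\frac32$ times $\varrho(v'^2+v^2)$. Hence $\min H\le C\delta^2/L$ there, and
$$|H'|\le3\varrho|f|(v'^2+v^2)^{1/2}+\varrho^{-2}H.$$
The first term has integral at most $Ca\delta$, and $\varrho^{-2}$ has bounded integral. Gronwall's inequality gives $H\le CX$ on this interval.

On a polar cap $\{\varrho\le1\}$, whose radius is below $1.1$, the equation $(\varrho v')'=\varrho(f-v)$ gives $|v'(r)|\le Ca+0.6\,r\sup|v|$, with the supremum taken over the cap. Integrating from the edge of the cap we get $\sup|v|\le C\sqrt X+Ca+\frac12\sup|v|$. Also $a\le C\sqrt X$, because $a\le C\delta$. Altogether
$$v'^2\le\frac{CX}{1+\varrho}\qquad\text{on }(0,\pi L).$$
This implies (\ref{4.2}), since $\T(v)=2\pi\int\varrho'v'^3dr$ and $\int(1+\varrho)^{-3/2}dr\le C$.
\end{proof}

\section{Proof of the main results}

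In the next two lemmas $S$ is an ovaloid and $y_0$ is an equilibrium that satisfies (\ref{3.3}) and $y_0-\mathrm{id}\in\HH$. Its existence is proved afterwards. Given $y\in W^{1,3}$, we write
$$d=d(y),\qquad\delta=h^{-3/2}d.$$
An ovaloid need not have principal coordinates at its umbilics, so we derive the version of (\ref{1.4}) that we need.

\begin{lemma}\label{lem:5.1}
There is $\delta_0\in(0,1)$ with the following property. If $\delta\le\delta_0$, then after composing $y$ with a rigid motion we have $u:=y-y_0\in\HH$ and
$$\nabla y=(I+A)(I+Z)F_0,\qquad I+A\colon S\to SO(3),$$
where, with $\bar u=U+wn$,
\begin{equation}\label{5.1}
\|Z\|+\|u\|+\|U\|_{H^1}+\|w\|+\|A\|_4^2+h^{1/2}(\|A\|+\|\nabla u\|)\le Cd,\qquad\|A\|_\infty\le Ch^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Take a maximal $h$-separated set $\{x_i\}\subset S$, and let $\Omega_i$ be the part of $\Omega$ over the disc of radius $6h$ about $x_i$. Applying (\ref{1.3}) to $y\circ y_0^{-1}$ on $y_0(\Omega_i)$ gives rotations $R_i$ with $h^{-1}\int_{\Omega_i}|\nabla yF_0^{-1}-R_i|^2=d_i^2$ and $\sum d_i^2\le Cd^2$. Neighbouring rotations differ by at most $C(d_i+d_j)/h\le Ch^{1/2}$. We glue them by a partition of unity subordinate to the discs of radius $2h$ and project onto $SO(3)$. This gives $R\colon S\to SO(3)$ with
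$$\|\nabla yF_0^{-1}-R\|+h\|\nabla_SR\|+h^2\|\nabla_SR\|_\infty\le Cd.$$
By Poincar\'e's inequality $\|R-R'\|\le Cd/h$ for a constant rotation $R'$, so $\mathcal M(y)=R'\mathcal M(y_0)+O(d/h)$. The matrix $\mathcal M(y_0)=I+O(h)$ is symmetric. Hence the rotation $R''$ in the polar decomposition of $\mathcal M(y)$ is within $Cd/h$ of $R'$. We multiply $y$ and $R$ by $(R'')^T$ and translate $y$ so that $u\in\HH$. With $A=R-I$ we then have $\|Z\|\le Cd$, $\|A\|_{H^1}\le Cd/h$ and
$$\|A\|_\infty\le C\|A\|_{W^{1,8/3}}\le Ch^{-5/4}d\le Ch^{1/4}.$$

Since $\nabla u=(A+Z+AZ)F_0$, formula (\ref{2.1}) gives
\begin{equation}\label{5.2}
\nabla u=A+O_2(d),\qquad\nabla_S\bar u=AP+O_2(d),\qquad u=\bar u+O_2(d).
\end{equation}
Multiply the middle relation by $AP$ and integrate by parts. As $|A|\le C|AP|$ for $I+A\in SO(3)$, we arrive at the interpolation inequality
\begin{equation}\label{5.3}
\|A\|^2\le C\Big(\frac{\|\bar u\|\,d}{h}+d^2\Big).
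\end{equation}
Put $d_*=d+\|A\|_4^2$. From $\sym A=-\frac12A^TA$ we get $\|\gamma(\bar u)\|\le Cd_*$, so Lemma~\ref{lem:4.1} gives $\|U\|_{H^1}+\|w\|\le Cd_*$. Then $\|A\|\le Ch^{-1/2}d_*$ by (\ref{5.3}), and Ladyzhenskaya's inequality yields
$$\|A\|_4^2\le C\|A\|\,\|A\|_{H^1}\le C\delta d_*.$$
For small $\delta_0$ it follows that $d_*\le2d$, and (\ref{5.1}) is proved.
\end{proof}

The rigid motion just constructed is the identity if $y-y_0\in\HH$ and $\nabla y$ is uniformly close to $I$. It preserves axial symmetry, since $\mathcal M(y)$ commutes with the rotations about the axis when $y$ does. The following lemma is the main lower bound.

\begin{lemma}\label{lem:5.2}
If $h^{1/4}\le\eps\le1$ and $\delta\le\delta_0$, then
\begin{equation}\label{5.4}
h^{-1}\big(\E(y)-\E(y_0)\big)\ge(c\eps-Ch^{1/4}-C\delta^m)\,d^2
\end{equation}
with $m=1$. For the unit sphere with $g=1$ one may take $m=2$, and $m=4$ if in addition $y$ and $y_0$ are axisymmetric.
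\end{lemma}

\begin{proof}
Normalize $y$ as in Lemma~\ref{lem:5.1} and put $G=\sym Z$. In this proof $\simeq$ and $\succeq$ denote equality and inequality up to an error of at most $Ch^{1/4}d^2$.

\textbf{Step 1. The moments of the strain.} By (\ref{5.1}),
\begin{equation}\label{5.5}
\nabla u=A+Z+O_2(h^{1/4}d).
\end{equation}
By (\ref{2.2}) and (\ref{5.2}) we have $AP=n\otimes\nabla w+O_2(d)$. Since $\sym A=O_2(d)$, also $PAn=-\nabla w+O_2(d)$. Define
$$\theta=-\frac{12}{hg}P\int su\,ds=-6P\int\Big(\frac14-s^2\Big)\nabla u\,n\,ds.$$
The second expression shows that $\theta=\nabla w+O_2(d)$. We differentiate the first one and use (\ref{2.1}), (\ref{5.5}) and the fact that $A$ does not depend on $s$. This gives
\begin{equation}\label{5.6}
\|\theta\|_{H^1}\le\frac{Cd}h,\qquad\int sPGP\,ds=-\frac{hg}{12}\sym\nabla\theta+O_2(h^{1/4}d).
\end{equation}

Next we replace $w$ by a smooth function. Let $\mathcal X$ be the span of the eigenfunctions of $-\Delta$ on $S$ with eigenvalues in $(0,h^{-2}]$, and define $\psi\in\mathcal X$ by
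\begin{equation}\label{5.7}
\int_Sg^3(\Delta\psi-\dv\theta)f=0\qquad\text{for all }f\in\mathcal X.
\end{equation}
The function $z=\Delta\psi-\dv\theta$ has mean zero and $\|z\|\le Cd/h$. By (\ref{5.7}), $g^3z$ is a constant plus a function with eigenvalues above $h^{-2}$. That function has $H^{-1}$ norm at most $Cd$, and $\int z=0$ then bounds the constant by $Cd$. Hence $\|z\|_{H^{-1}}\le Cd$, and so $\|\nabla(\psi-w)\|\le Cd$. Together with $\|w\|\le Cd$ and $\|\Delta\psi\|\le Cd/h$, interpolation gives
\begin{equation}\label{5.8}
\|\psi\|+h^{1/2}\|\nabla\psi\|+h\|\nabla^2\psi\|+h^2\|\nabla^2\psi\|_\infty\le Cd,\qquad\|\nabla\psi\|_4^2\le C\delta d.
\end{equation}
Here we used that $\|\nabla^2f\|_\infty\le C\|f\|_{H^2}^{1/2}\|f\|_{H^4}^{1/2}\le Ch^{-1}\|f\|_{H^2}$ on $\mathcal X$. As for $A$, it follows that $\|\nabla\psi\|_\infty\le Ch^{1/4}$.

Since $AP=n\otimes\nabla\psi+O_2(d)$, the difference $PA^TAP-\nabla\psi\otimes\nabla\psi$ is at most $Ch^{1/4}d$ in $L^2$ and at most $Ch^{-1/2}d^2$ in $L^1$. Averaging (\ref{5.5}), we conclude that
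\begin{equation}\label{5.9}
P\bar GP=\sym\nabla U+wb+\tfrac12\nabla\psi\otimes\nabla\psi+O_2(h^{1/4}d).
\end{equation}

\textbf{Step 2. Expansion of the energy.} Put $\Phi=W((I+Z)F_0)-W(F_0)-\sigma:Z$ and $\rho=\dist(I+Z,SO(3))$, so that $\|\rho\|=d$. Frame indifference and $\mathcal R(y_0)[u]=0$ give the identity
$$h^{-1}\big(\E(y)-\E(y_0)\big)=\av{\Phi+\tfrac12\sigma:A^TA-\sigma:AZ}+\lambda h\mathcal P(u).$$
We have $|\nabla u|^3\le C(|A|^3+|Z|^2+\rho^3)$. Thus (\ref{2.7}), (\ref{5.1}) and Poincar\'e's inequality in $L^3$ give $h|\mathcal P(u)|\le Ch^{1/4}d^2+Ch\av{\rho^3}$. Using (\ref{3.3}) and the $L^1$ bound of Step 1, we get
\begin{equation}\label{5.10}
h^{-1}\big(\E(y)-\E(y_0)\big)\succeq\av\Phi-\frac{\lambda h}2\int_SN\nabla\psi\cdot\nabla\psi-Ch\av{\rho^3}.
\end{equation}

For every symmetric $T$ with $|T|\le Ch^{1/2}$ we claim the pointwise bounds
\begin{equation}\label{5.11}
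\Phi\ge c(\rho^2+\rho^3)-Ch^{1/4}|Z|^2,\qquad\Phi\ge T:G-\tfrac12Q^*(T)-Ch^{1/4}|Z|^2.
\end{equation}
Where $|Z|\le h^{1/4}$, both follow from Taylor's formula $\Phi=\frac12Q(G)+O(h^{1/4}|Z|^2)$ and from $\rho\le|G|+C|Z|^2$. Where $|Z|>h^{1/4}$, (\ref{2.4}) gives $\Phi\ge c(\rho^2+\rho^3)-Ch^2-Ch|Z|$, and each of $h^2$, $h|Z|$ and $|T||Z|$ is at most $Ch^{1/4}|Z|^2$.

It now suffices to prove that
\begin{equation}\label{5.12}
\av\Phi\succeq kYh\int_Sg^2\,\wh b\,\nabla\psi\cdot\nabla\psi-C\delta^md^2.
\end{equation}
Indeed, in (\ref{5.10}) we then bound $\eps\av\Phi$ by the first inequality of (\ref{5.11}), which absorbs $Ch\av{\rho^3}$, and we bound $(1-\eps)\av\Phi$ by (\ref{5.12}). Since $\lambda N\le2(1-\eps)kYg^2\wh b$, the result is (\ref{5.4}).

\textbf{Step 3. The test stress.} Let $\mathcal D(T)=\iint g\,(T:G-\frac12Q^*(T))\,ds\,dA$. By (\ref{5.11}), $\av\Phi\succeq\mathcal D(T)$ whenever $\|T\|\le Cd$ and $\|T\|_\infty\le Ch^{1/2}$. By (\ref{5.8}) we may take
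$$T=-kYhg\,\wh{\nabla^2\psi}-hgs\,\LL_2\nabla^2\psi.$$
From (\ref{2.5}) and (\ref{2.3}),
$$\frac12\iint g\,Q^*(T)\simeq k^2Yh^2\int_Sg^3(\Delta\psi)^2.$$
By (\ref{5.6}), (\ref{2.3}) and (\ref{5.7}), the second summand of $T$ contributes the same amount to $\iint g\,T:G$:
$$\frac{h^2}{12}\int_Sg^3\,\LL_2\nabla^2\psi:\nabla\theta\simeq k^2Yh^2\int_Sg^3\Delta\psi\,\dv\theta=k^2Yh^2\int_Sg^3(\Delta\psi)^2.$$
Therefore $\mathcal D(T)\simeq-kYh\int_Sg^2\,\wh{\nabla^2\psi}:\bar G$. We insert (\ref{5.9}). The term with $\nabla U$ is negligible by (\ref{2.3}). In the term with $wb$ we write $\wh{\nabla^2\psi}:b=\wh b:\nabla^2\psi$, integrate by parts, and replace $\nabla w$ by $\nabla\psi$, with an error $O(h^{1/2}d^2)$. Hence
\begin{equation}\label{5.13}
\mathcal D(T)\simeq kYh\int_Sg^2\,\wh b\,\nabla\psi\cdot\nabla\psi-\frac{kYh}2\int_Sg^2\,\wh{\nabla^2\psi}\,\nabla\psi\cdot\nabla\psi.
\end{equation}
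The last term is at most $C\delta d^2$ in absolute value by (\ref{5.8}). This proves (\ref{5.12}) with $m=1$.

\textbf{Step 4. The sphere.} Now $g=1$ and $b=P$. Let $\psi_1$ be the part of $\psi$ with eigenvalues at least $h^{-1/2}$, let $\mu=\psi_1+kh\Delta\psi_1$, and let $f\in\mathcal X$ solve $\Delta f=\mu$. Then $\|f\|_{H^2}\le Cd$ and $\|\nabla f\|\le Ch^{1/4}d$, and the stress $T+Y\wh{\nabla^2f}$ is admissible in Step 3. By (\ref{5.9}), (\ref{2.5}), (\ref{2.3}) and $\int w\Delta f\simeq\int\psi\mu$,
\begin{align*}
\mathcal D(T+Y\wh{\nabla^2f})-\mathcal D(T)&\simeq Y\int_S\Big(\mu(\psi+kh\Delta\psi)-\tfrac12\mu^2+\tfrac12\wh{\nabla^2f}\,\nabla\psi\cdot\nabla\psi\Big)\\
&\ge\frac Y4\|\mu\|^2-C\|\nabla\psi\|_4^4.
\end{align*}
The remaining part of $\psi$ satisfies $\|\psi-\psi_1\|_{H^2}\le Ch^{-1/2}d$ and $\|\nabla(\psi-\psi_1)\|_4\le Ch^{-3/8}d$. Hence $h\T(\psi)\simeq h\T(\psi_1)$ and $\|\nabla\psi\|_4^4\simeq\|\nabla\psi_1\|_4^4$.

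Write $\psi_1(x)=kh\,v(Lx)$, where $v$ is defined on the sphere of radius $L=(kh)^{-1/2}$. Then $\|v\|_{H^2}\le C\delta$. With $a=\|\Delta v+v\|$, the last display and (\ref{5.13}) give
$$\av\Phi\succeq kYh\|\nabla\psi\|^2+h^3\big(ca^2-C|\T(v)|-C\|\nabla v\|_4^4\big).$$
By (\ref{4.1}) and Young's inequality, the bracket is at least $-C\delta^4-Ch^{1/4}\delta^2$. In the axisymmetric case $u$, $\theta$, $\psi$ and $v$ are axisymmetric, and by (\ref{4.2}) the bracket is at least
$$ca^2-C(\delta a)^{3/2}-C\delta^3a-Ch^{1/4}\delta^2\ge-C\delta^6-Ch^{1/4}\delta^2.$$
Since $h^3\delta^2=d^2$, we obtain (\ref{5.12}) with $m=2$ and $m=4$ respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3.1}(i)]
We construct an approximate equilibrium and then correct it. For plates, exact equilibria were obtained from approximate ones by Monneau \cite{Mo}.

\textbf{Step 1. Approximate equilibria.} Let $\mathcal S$ be the class of fields that are smooth in $(x,s,h,\lambda)\in S\times[-\frac12,\frac12]\times[0,h_0]\times[0,\lambda_*]$. Let $\mathcal F$ be the class of functionals
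$$\ell(\phi)=\iint(\Xi:\nabla\phi+f\cdot\phi)\,ds\,dA,\qquad\Xi,f\in\mathcal S,$$
and write $\equiv$ for equality modulo $h\mathcal F$. We claim: \textit{if $\ell\in\mathcal F$ is $O(h)$ on each infinitesimal rigid motion, then there is $v\in\HH$ with $v,\nabla v\in\mathcal S$ and $\av{\LL\nabla v:\nabla\phi}\equiv\ell(\phi)$.}

We may freeze $\Xi$ and $f$ at $h=0$. A field $v=v_0(x)+hg\,v_1(x,s)$ has $\nabla v\in\nabla_Sv_0+\partial_sv_1\otimes n+h\mathcal S$ by (\ref{2.1}). First take $v_0=0$ and solve $g\,\LL(\partial_sv_1\otimes n)n=\Xi n$ for $v_1$. Subtracting the contribution of this field, which vanishes on infinitesimal rigid motions, reduces the claim to the case $\Xi n=0$.

In that case $\iint\Xi:\nabla\phi\equiv\iint\Xi:\nabla_S\phi$, and integration by parts on $S$ reduces it to $\Xi=0$. Next, $f-\bar f=\partial_sa$ with $a=0$ at $s=\pm\frac12$, and $\partial_s\phi=hg\nabla\phi\,n$. Thus we may replace $f$ by $\bar f$, which is orthogonal to the infinitesimal rigid motions by hypothesis. Take $v_0$ from Lemma~\ref{lem:4.1}(b), and choose $v_1$ so that $\LL(\nabla_Sv_0+\partial_sv_1\otimes n)=\LL_2\gamma(v_0)$. After subtracting an infinitesimal rigid motion, the claim follows.

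Start with $y^{(0)}=\mathrm{id}$, for which $\mathcal R(y^{(0)})\in h\mathcal F$. Suppose that $y^{(j)}-\mathrm{id}$ and its gradient lie in $h\mathcal S$, and that $\mathcal R(y^{(j)})=h^{j+1}\ell$ with $\ell\in\mathcal F$. By invariance, $\ell$ vanishes on all fields $a+\omega\times y^{(j)}$ with $a,\omega\in\R^3$. So the claim applies, and $y^{(j+1)}=y^{(j)}-h^{j+1}v$ satisfies $\mathcal R(y^{(j+1)})\in h^{j+2}\mathcal F$.

At the first step $\ell(\phi)\equiv\lambda\iint n\cdot\phi$, so $g\LL_2\gamma(v_0)=\lambda N$ by Lemma~\ref{lem:4.1}(c). Hence every $y^{(j)}$ with $j\ge1$ satisfies (\ref{3.3}). For $\lambda=0$ all of them equal the identity.

\textbf{Step 2. Correction.} Suppose that for a given $\lambda$,
\begin{equation}\label{5.14}
D\mathcal R(y^{(j)})[\phi,\phi]\ge h^2\|\nabla\phi\|^2\qquad\text{for all }\phi\in\HH.
\end{equation}
Then the problem $D\mathcal R(y^{(j)})[v,\phi]=\av{\Xi:\nabla\phi+f\cdot\phi}$, $\phi\in\HH$, has a unique solution $v\in\HH$. The equation holds for all $\phi$ once we add to $f$ a combination of the six smooth fields that define $\HH$. The coefficients of this combination are found by testing with infinitesimal rigid motions.

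This is a traction problem with smooth coefficients and principal part $\LL+O(h)$. Elliptic regularity on the cells $\Omega_i$, rescaled to unit size, gives
$$\|v\|_{H^3}\le Ch^{-q}(\|\Xi\|_{H^2}+\|f\|_{H^1})$$
with an integer $q\ge1$ independent of $j$. The space $H^2(\Omega)$ is an algebra embedded in $C(\bar\Omega)$, with constants polynomial in $1/h$. After increasing $q$, we therefore have $\|\nabla v\|_\infty\le Ch^{-q}\|v\|_{H^3}$. Likewise, the map from $H^3$ to $H^2\times H^1$ that sends $y$ to the coefficients of (\ref{2.6}) has second derivative at most $Ch^{-q}$ on the ball of radius $h^q$ about $y^{(j)}$.

The functional $\mathcal R(y^{(j)})$ is represented by a pair $(\Xi,f)$ of norm at most $Ch^{j-1}$. Fix $j=4q+4$. The contraction principle in a ball of radius $Ch^{3q+3}$ yields $y_0\in y^{(j)}+\HH$ such that $\mathcal R(y_0)=0$ on $\HH$ and $\|\nabla y_0-\nabla y^{(j)}\|_\infty\le h^3$. By invariance $\mathcal R(y_0)$ also vanishes on the fields $a+\omega\times y_0$, which complement $\HH$. Thus $y_0$ is an equilibrium satisfying (\ref{3.3}).

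\textbf{Step 3. Continuation.} Choose $C_0$ so large that (\ref{5.4}) implies (\ref{3.4}) for $\eps\ge C_0h^{1/4}$. In particular $y_0$ is then stable. Apply (\ref{3.4}) and (\ref{5.1}) to $y_0+\alpha\phi$ with smooth $\phi\in\HH$, and let $\alpha\to0$. We get $D\mathcal R(y_0)[\phi,\phi]\ge c\eps h\|\nabla\phi\|^2$. Consequently (\ref{5.14}) holds with $2h^2$ in place of $h^2$.

The same reasoning with $y_0=\mathrm{id}$ proves (\ref{5.14}) for $\lambda=0$. So the set of $\lambda\in[0,\lambda_*(1-C_0h^{1/4})]$ for which (\ref{5.14}) holds is nonempty, closed and open. Hence $y_0$ exists on the whole interval.

Finally, let $y$ be another equilibrium satisfying (\ref{3.3}). Since $\sigma=\LL(F_0-I)+O(h^2)$, and likewise for $y$, we have $d(y)\le Ch^2$. Applying (\ref{3.4}) in both directions gives $d(y)=0$, which proves uniqueness.
\end{proof}

\textbf{The Ansatz.} All upper bounds come from one Kirchhoff type construction. Given a tangent field $U$ and a function $w$ on $S$, put $t=hgs$ and
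\begin{equation}\label{5.15}
\begin{aligned}
E(U,w)&=\sym\nabla U+wb+\tfrac12\nabla w\otimes\nabla w,\\
u(U,w)&=U+wn-t\nabla w-\Big(\frac t2|\nabla w|^2+\frac\nu{1-\nu}\Big(t\tr E(U,w)-\frac{t^2}2\Delta w\Big)\Big)n.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:5.3}
Let $S$ be arbitrary and let $y_0$ be an equilibrium with $|F_0-I|\le Mh$. Put $\Sigma=g\,(P\bar\sigma P+(\bar\sigma n\cdot n)P)$. Let $U,w$ be smooth and supported in a set of area $\kappa$, with $|\nabla^iU|\le Mh^{(3-i)/2}$ and $|\nabla^iw|\le Mh^{(2-i)/2}$ for $0\le i\le3$. Then for $0\le\alpha\le1$ the field $u_\alpha=u(\alpha U,\alpha w)$ satisfies
\begin{align*}
\frac{\E(y_0+u_\alpha)-\E(y_0)}h={}&\frac12\int_S\Big(gQ_2(E(\alpha U,\alpha w))+\frac{\alpha^2h^2g^3}{12}Q_2(\nabla^2w)+\alpha^2\Sigma\nabla w\cdot\nabla w\Big)\\
&+O(\alpha^2h^{5/2}\kappa),
\end{align*}
where the constant depends also on $M$ and $\lambda$.
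\end{lemma}

\begin{proof}
Let $B=\nabla u_\alpha F_0^{-1}$ and $\Gamma=\sym B+\frac12B^TB$. Put $E'=E(\alpha U,\alpha w)-\alpha t\nabla^2w$. Differentiating (\ref{5.15}), we find
\begin{align*}
B^TB&=\alpha^2(\nabla w\otimes\nabla w+|\nabla w|^2n\otimes n)+O(\alpha^2h^{3/2}),\\
\Gamma&=E'-\frac{\nu\tr E'}{1-\nu}\,n\otimes n+O(\alpha h^{3/2}).
\end{align*}
By frame indifference and (\ref{2.5}),
$$W((I+B)F_0)=W(\sqrt{I+2\Gamma}\,F_0)=W(F_0)+\sigma:B+\tfrac12\sigma:B^TB+\tfrac12Q_2(E')+O(\alpha^2h^{5/2}).$$
The integral of $\sigma:B$ cancels the first variation of the pressure term. By (\ref{2.7}), $h\mathcal P(u_\alpha)=O(\alpha^2h^{5/2}\kappa)$. Integration in $s$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3.1}(ii)]
Suppose that such stable equilibria exist along a sequence $h\to0$. Passing to a subsequence, $\sigma/h\rightharpoonup\tau$ weakly-$*$ in $L^\infty(S\times(-\frac12,\frac12))$. Testing (\ref{2.6}) with $hg\,\phi_1(x,s)$ shows that $\tau n=0$. Testing it with $\phi(x)$ shows that $N'=-g\bar\tau/\lambda$ solves (\ref{3.1}). In particular $\Sigma/h\rightharpoonup-\lambda N'$.

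Let $a,\varphi$ be smooth functions on $S$ with $\xi=\nabla\varphi\ne0$ on the support of $a$. Put $e=\xi/|\xi|$ and $\beta=\wh be\cdot e$. There is a smooth tangent field $\eta$ on that support with
$$\sym(\eta\otimes\xi)+b=\beta(e^\perp\otimes e^\perp-\nu\,e\otimes e),$$
and the value of $Q_2$ on this tensor is $Y\beta^2$. Apply Lemma~\ref{lem:5.3} to
$$w=ha\cos(h^{-1/2}\varphi+\vartheta),\qquad U=h^{3/2}a\,\eta\sin(h^{-1/2}\varphi+\vartheta),$$
and add the results for $\vartheta=0$ and $\vartheta=\pi/2$, which removes the oscillation. Divide by $\alpha^2h^2$, and let first $\alpha\to0$ and then $h\to0$. Stability gives
$$\int_Sa^2\big(gY\beta^2+k^2Yg^3|\xi|^4-\lambda N'\xi\cdot\xi\big)\ge0.$$
Hence the bracket is nonnegative at every Lebesgue point of $N'$, for every $\xi\ne0$. Optimizing in $|\xi|$, we obtain $\lambda N'\le2kYg^2\wh b$ almost everywhere on the set $S_+$ where $b$ is positive definite.

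Contracting with $b$ gives $\lambda\le4kYg^2K$ on $S_+$. Thus $S_+$, which is open and nonempty, is also closed, and $S$ is an ovaloid. Then $N'=N$ by Lemma~\ref{lem:4.1}(c), so $\lambda\le\lambda_*$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3.2}]
\textbf{The lower bounds.} On the sphere, uniqueness and the normalization $y_0-\mathrm{id}\in\HH$ show that $y_0$ commutes with all rotations. Let $\delta_1=c_1\eps^{1/m}$ with $c_1$ small. By Lemma~\ref{lem:5.2}, $\E(y)-\E(y_0)\ge c\eps\delta^2h^4$ for $\delta\le\delta_1$. An admissible path therefore ends in $\{\delta>\delta_1\}$, and by continuity it meets $\{\delta=\delta_1\}$. The barrier is thus at least $c\eps^{1+2/m}h^4$. The values $m=1,2,4$ give the three lower bounds.

\textbf{Reduction of the upper bounds to the plane.} Let $z$ be normal coordinates at a point of $S$. For smooth compactly supported $V,v$ on $\R^2$, take
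$$U=(kh)^{3/2}V(z/\sqrt{kh}),\qquad w=kh\,v(z/\sqrt{kh}).$$
By Lemma~\ref{lem:5.3} and (\ref{3.3}), $h^{-4}(\E(y_0+u_\alpha)-\E(y_0))\to\frac12k^3\mathcal J(\alpha V,\alpha v)$ uniformly in $\alpha$, where
$$\mathcal J(V,v)=\int_{\R^2}\Big(gQ_2(E(V,v))+Yg^3(\Delta v)^2-\frac\lambda kN\nabla v\cdot\nabla v\Big)$$
and $g,b,N$ are frozen at the chosen point. It suffices to find a segment $\alpha\mapsto(\alpha V,\alpha v)$ on which $\mathcal J$ becomes negative, and to bound $\mathcal J$ on it.

\textbf{The inverted cap.} For (i) we smooth Pogorelov's mirror buckling \cite{Po}. Choose a smooth $\beta$ equal to $2$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, with $\int_0^1(2\beta-\beta^2)=0$. It is obtained by adding a suitable multiple of a bump function to a monotone profile. Let $q=\frac12bz\cdot z$. For large $L$ let $v=f(q)$ and $V=F(q)\,bz$, where $f,F$ vanish for large $q$ and
$$f'(q)=\beta\big((q-L^2)/L\big),\qquad F'=-\tfrac12f'^2.$$
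Then $E(V,v)=(F+f)b$. This vanishes outside the ring $L^2\le q\le L^2+L$, whose area is $O(L)$. On the ring $E(V,v)$, $\nabla v$ and $\nabla^2v$ are $O(L)$, and inside it $\nabla v=2bz$. Since $\int_{q\le L^2}bz\otimes bz=cL^4b$ and $N:b=1$, we get $\mathcal J(V,v)\le CL^3-c\lambda L^4<0$ for large $L$. This proves (i).

\textbf{The hexagonal patch.} On the sphere take $V=(1+\nu)\nabla v$. Then $E(V,v)=E_0+E_1$, where
$$E_0=(1+\nu)\nabla^2v-(\Delta v)I,\qquad E_1=(\Delta v+v)I+\tfrac12\nabla v\otimes\nabla v.$$
We have $\LL_2E_0=-Y\wh{\nabla^2v}$ and $\lambda N/k=2Y(1-\eps)I$. Expanding the square and integrating by parts gives
$$\mathcal J(V,v)=2Y\eps\|\nabla v\|^2-Y\T(v)+\int Q_2(E_1).$$
Therefore
\begin{equation}\label{5.16}
\mathcal J(\alpha V,\alpha v)\le C\alpha^2\big(\eps\|\nabla v\|^2+\|\Delta v+v\|^2\big)-Y\alpha^3\T(v)+C\alpha^4\|\nabla v\|_4^4.
\end{equation}
We use the resonance of three modes familiar from Koiter's analysis \cite{Ko}. The two localizations below follow the scalings of hexagon patches \cite{HL} and of spots \cite{LS} in the Swift-Hohenberg equation. Fix a smooth radial cutoff $\zeta\ge0$ equal to $1$ near the origin.

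Let $\xi_1,\xi_2,\xi_3$ be unit vectors with zero sum, put $c_i=\cos(\xi_i\cdot z)$, and take
$$v=\zeta(\sqrt\eps z)\,v_0,\qquad v_0=-(c_1+c_2+c_3).$$
Then $\det\nabla^2v_0=\frac34\sum_{i<j}c_ic_j$, so $v_0\det\nabla^2v_0$ has mean $-\frac9{16}$. Since $\T(v)=-2\int v\det\nabla^2v$, we get $\eps\T(v)\to\frac98\int\zeta^3$ as $\eps\to0$. Moreover $|\nabla v|\le C$ and $|\Delta v+v|\le C\sqrt\eps$ on a support of area $C/\eps$. By (\ref{5.16}),
$$\mathcal J(\alpha V,\alpha v)\le C\alpha^2-c\alpha^3/\eps+C\alpha^4/\eps.$$
For a large fixed $C_1$ and small $\eps$, this is negative at $\alpha=C_1\eps$ and at most $C\eps^2$ on $[0,C_1\eps]$. Hence $\mathcal B\le C\eps^2h^4$.

\textbf{The single dimple.} Take $v=-\zeta(\sqrt\eps z)J_0(|z|)$, where $J_0$ is the Bessel function. The resulting path is axisymmetric. We have $|\nabla v|+\eps^{-1/2}|\Delta v+v|\le C(1+|z|)^{-1/2}$. By dominated convergence and Sonine's formula $\int_0^\infty J_1^3\,dr=\sqrt3/(2\pi)$, see \cite[\S13.46]{Wa},
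$$\T(v)=2\pi\int_0^\infty v'^3\,dr\to\sqrt3\qquad\text{as }\eps\to0.$$
Thus (\ref{5.16}) gives
$$\mathcal J(\alpha V,\alpha v)\le C\eps^{1/2}\alpha^2-c\alpha^3+C\alpha^4\log(1/\eps).$$
For a large fixed $C_1$ and small $\eps$, this is negative at $\alpha=C_1\eps^{1/2}$ and at most $C\eps^{3/2}$ on $[0,C_1\eps^{1/2}]$. Hence $\mathcal B_{\rm ax}\le C\eps^{3/2}h^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3.3}]
We may assume that $S$ is an ovaloid. By (\ref{3.6}), H\"older's inequality, the identity $\int_SK=4\pi$ and the isoperimetric inequality,
$$\Big(\frac{4kY}{\lambda_*}\Big)^{1/2}\int_Sg\ \ge\ \int_SK^{-1/2}\ \ge\ \frac{|S|^{3/2}}{(4\pi)^{1/2}}\ \ge\ 3\mathcal V_0.$$
Equality in the last step forces $S$ to be a sphere, and equality in the first then forces $g$ to be constant. Conversely, on a sphere of radius $r$ with constant $g$ we have $N=rP/2$ and $\lambda_*=4kYg^2/r^2$, so equality holds.
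\end{proof}

\begin{thebibliography}{99}
\bibitem{BK} L. Baumgarten and J. Kierfeld. Shallow shell theory of the buckling energy barrier: from the Pogorelov state to softening and imperfection sensitivity close to the buckling pressure. \textit{Phys. Rev. E} 99 (2019), 022803.
\bibitem{FJM} G. Friesecke, R. D. James and S. M\"uller. A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity. \textit{Comm. Pure Appl. Math.} 55 (2002), 1461--1506.
\bibitem{Fu} Y. B. Fu. Some asymptotic results concerning the buckling of a spherical shell of arbitrary thickness. \textit{Int. J. Non-Linear Mech.} 33 (1998), 1111--1122.
\bibitem{GR} T. H. Giang and F. Riva. Von K\'arm\'an theories for thin elastic shells subject to pressure. arXiv:2610.06048.
\bibitem{GH} Y. Grabovsky and D. Harutyunyan. Rigorous derivation of the formula for the buckling load in axially compressed circular cylindrical shells. \textit{J. Elasticity} 120 (2015), 249--276.
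\bibitem{GT} Y. Grabovsky and L. Truskinovsky. The flip side of buckling. \textit{Contin. Mech. Thermodyn.} 19 (2007), 211--243.
\bibitem{Ha1} D. Harutyunyan. Gaussian curvature as an identifier of shell rigidity. arXiv:1606.03613.
\bibitem{Ha2} D. Harutyunyan. The sharp $L^p$ Korn interpolation and second inequalities in thin domains. arXiv preprint, September 2018.
\bibitem{Ha3} D. Harutyunyan. The asymptotically sharp geometric rigidity interpolation estimate in thin bi-Lipschitz domains. arXiv:1902.03311.
\bibitem{Ha4} D. Harutyunyan. A hint on the localization of the buckling deformation at vanishing curvature points on thin elliptic shells. arXiv:2104.11853.
\bibitem{HR} D. Harutyunyan and A. M. Rodrigues. The buckling load of cylindrical shells under axial compression depends on the cross-section curvature. arXiv:2202.13299.
\bibitem{HL} D. J. Hill and D. J. B. Lloyd. Radial amplitude equations for fully localised planar patterns. arXiv:2403.02949.
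\bibitem{HLP} J. Hor\'ak, G. J. Lord and M. A. Peletier. Cylinder buckling: the mountain pass as an organizing center. \textit{SIAM J. Appl. Math.} 66 (2006), 1793--1824.
\bibitem{HT} J. W. Hutchinson and J. M. T. Thompson. Nonlinear buckling behaviour of spherical shells: barriers and symmetry-breaking dimples. \textit{Phil. Trans. R. Soc. A} 375 (2017), 20160154.
\bibitem{KT} Th. von K\'arm\'an and H. S. Tsien. The buckling of spherical shells by external pressure. \textit{J. Aeronaut. Sci.} 7 (1939), 43--50.
\bibitem{Ke} J. B. Keller. The shape of the strongest column. \textit{Arch. Rational Mech. Anal.} 5 (1960), 275--285.
\bibitem{Ko} W. T. Koiter. The nonlinear buckling problem of a complete spherical shell under uniform external pressure. \textit{Proc. Kon. Ned. Akad. Wet. B} 72 (1969), 40--123.
\bibitem{LS} D. J. B. Lloyd and B. Sandstede. Localized radial solutions of the Swift-Hohenberg equation. \textit{Nonlinearity} 22 (2009), 485--524.
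\bibitem{Mo} R. Monneau. Justification of the nonlinear Kirchhoff-Love theory of plates as the application of a new singular inverse method. \textit{Arch. Ration. Mech. Anal.} 169 (2003), 1--34.
\bibitem{Po} A. V. Pogorelov. \textit{Bendings of Surfaces and Stability of Shells.} Amer. Math. Soc., 1988.
\bibitem{Sp} M. Spivak. \textit{A Comprehensive Introduction to Differential Geometry,} Vol. V. Publish or Perish, 1979.
\bibitem{Tao} T. Tao. Multilinear weighted convolution of $L^2$ functions, and applications to nonlinear dispersive equations. \textit{Amer. J. Math.} 123 (2001), 839--908.
\bibitem{TS} P. E. Tovstik and A. L. Smirnov. \textit{Asymptotic Methods in the Buckling Theory of Elastic Shells.} World Scientific, 2001.
\bibitem{Wa} G. N. Watson. \textit{A Treatise on the Theory of Bessel Functions,} 2nd ed. Cambridge University Press, 1944.
\bibitem{Yao} P.-F. Yao. Optimal exponentials of thickness in Korn's inequalities for parabolic and elliptic shells. arXiv:1807.11114.
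\bibitem{Zo} R. Zoelly. \textit{Ueber ein Knickungsproblem an der Kugelschale.} Thesis, ETH Z\"urich, 1915.
\end{thebibliography}
\end{document}
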